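\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\Top}{\mathbf{Top}}
\newcommand{\mfld}{\mathbf{Mfld}}
\newcommand{\disk}{\mathbf{Disk}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Alg}{\operatorname{Alg}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cut}[1]{\langle #1\rangle}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
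\newtheorem{mydef}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\newtheorem{construction}[equation]{Construction}

\begin{document}

\title{Equivariant nonabelian Poincar\'e duality and the recognition of loop spaces for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove equivariant nonabelian Poincar\'e duality for every compact Lie group $G$ and every smooth $G$-manifold, with twisted coefficients, under a connectivity condition which we show to be necessary. This extends the theorem of Horev--Klang--Zou for finite groups and $V$-framed manifolds. We then characterize the algebras to which the duality applies. We define $\EE_V$-algebras for compact Lie groups, using tubular neighborhoods of orbits of all dimensions and a Wirthm\"uller condition, and prove that the grouplike ones are exactly the $V$-fold loop spaces. The same holds for arbitrary tangential structures. As consequences, we compute the factorization homology of any grouplike algebra over any $G$-manifold, and obtain a recognition principle for connective genuine $G$-spectra.
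\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we study nonabelian Poincar\'e duality for manifolds with an action of a compact Lie group. The nonequivariant theorem is due to Salvatore \cite{Salvatore}, Lurie \cite[5.5.6.6]{HA} and Ayala--Francis \cite{AF}. It says that the space of compactly supported maps from an $n$-manifold to an $(n-1)$-connected space can be assembled from the maps supported on finitely many disks. Together with May's recognition principle \cite{May}, it computes factorization homology with coefficients in any grouplike $\EE_n$-algebra in spaces.

For a finite group $G$ and a representation $V$, both results have equivariant versions. Building on \cite{Horev} and \cite{Zou}, Horev--Klang--Zou \cite[Theorem 4.0.1]{HKZ} proved that
\[
\int_M\Omega^VX\simeq \Map_*(M^+,X)
\]
when $M$ is $V$-framed and $\pi_k(X^H)=0$ for all $H$ and all $k<\dim V^H$. Guillou--May \cite{GM} proved the recognition principle when $V$ has a trivial summand or the algebra is connected, and Juran \cite{Juran} removed these restrictions.

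\medskip
For groups of positive dimension, finite configurations of points no longer suffice. Segal showed that the approximation theorem already fails for the circle; see the appendix of \cite{Blumberg}. Factorization homology for such groups has been constructed over the orbits with finite stabilizers \cite{Miladinovic}, and from finite configurations \cite{BHM}. On the side of loop spaces, Caruso--Waner \cite{CW} approximated $(\Omega^V\Sigma^VX)^G$ for large $V$ by configurations of orbits, and Blumberg \cite{Blumberg} characterized the continuous functors that represent genuine homology theories. We know of no earlier recognition principle for $V$-fold loop spaces in this generality.

\medskip
Let $G$ be a compact Lie group. We take a \emph{$G$-disk} to be a tubular neighborhood of finitely many orbits, of any dimensions. Fix a $G$-vector bundle $\xi\to B$. A \emph{$\xi$-framing} of a $G$-manifold $M$ is a bundle map $TM\to\xi$. This is no restriction on $M$, since we may take $\xi=TM$. A \emph{coefficient system} is a $G$-fibration $E\to B$ with a section. We call it \emph{$\xi$-connective} if
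\[
\pi_k(E_b^H)=0\quad\text{for all closed }H\subset G,\ b\in B^H\text{ and }k<\dim\xi_b^H.
\]
Compactly supported sections of $E$ over disks form an algebra $\Omega^\xi E$.

\paragraph{Theorem 1.} (Theorem~\ref{thm:NPD}) If $E$ is $\xi$-connective, then for every $\xi$-framed $G$-manifold $M$ the natural map
\[
\int_M\Omega^\xi E\longrightarrow\Gamma_c(M;E)
\]
to the space of compactly supported sections is an equivalence of $G$-spaces.

\medskip
The theorem of \cite{HKZ} is the case in which $G$ is finite and $B$ is a point. Neither the connectivity condition nor the use of orbits of positive dimension can be dropped.

\paragraph{Theorem 2.} (Theorems~\ref{thm:sharp} and~\ref{thm:finite}) The conclusion of Theorem 1 holds for $G$ and all its closed subgroups if and only if $E$ is $\xi$-connective. If $E$ is $\xi$-connective and only disks around finite orbits are used, then on $G$-fixed points one obtains the sections supported in a tubular neighborhood of $M^{G_0}$, where $G_0$ is the identity component.

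\medskip
We next remove the assumption that the coefficients are given as a loop space. In Definition~\ref{def:alg} we introduce \emph{$\EE_\xi$-algebras}. For finite groups, the Segal condition says that the label of an orbit $H/K$ is a $K$-fixed point of the algebra. In general we require it to be a $K$-fixed point of the bar construction along the tangent space of the orbit. For finite $G$ and $\xi=V$ this gives the usual $\EE_V$-algebras.

\paragraph{Theorem 3.} (Theorem~\ref{thm:rec}) The functor $\Omega^\xi$ is an equivalence from the $\infty$-category of $\xi$-connective coefficient systems to the $\infty$-category of grouplike $\EE_\xi$-algebras.

\medskip
We write $\BB^\xi$ for the inverse.

\paragraph{Corollary 4.} (Section~\ref{sec:app}) Let $G$ be any compact Lie group.
\begin{enumerate}
\item For every grouplike $\EE_\xi$-algebra $A$ and every $\xi$-framed $G$-manifold $M$, there is a natural equivalence of $G$-spaces $\int_MA\simeq\Gamma_c(M;\BB^\xi A)$.
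\item A pointed $G$-space is a $V$-fold loop space if and only if it underlies a grouplike $\EE_V$-algebra.
\item Connective genuine $G$-spectra are equivalent to compatible systems of grouplike $\EE_V$-algebras, as $V$ exhausts a complete universe.
\end{enumerate}
All our algebras take values in spaces. We do not construct norms of spectra along orbits of positive dimension.

\medskip
Several of the ideas come from earlier work. On $G$-fixed points, Theorem 1 is closely related to the stratified duality theorem of Ayala--Francis--Tanaka \cite[Theorem 3.18]{AFT} for the orbit space, although we do not use that result. Our use of the Seifert--van Kampen theorem follows Lurie \cite[\S5.5]{HA}, and our Morse-theoretic induction adapts \cite[\S3]{HKZ}. Configurations of orbits go back to \cite{CW}, and our Wirthm\"uller condition is an unstable analogue of Blumberg's condition in \cite{Blumberg}. Discarding the part of a configuration outside a tube is the device of Segal \cite{Segal} and McDuff \cite{McDuff}. The action of the punctured representation on the fixed points of an algebra is central in \cite{Juran}.

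\paragraph{Structure of the paper.}
Section~\ref{sec:FH} defines factorization homology and shows that every $G$-manifold can be reduced to disks by cutting along hypersurfaces. Section~\ref{sec:NPD} proves Theorems 1 and 2. Section~\ref{sec:rec} defines $\EE_\xi$-algebras and proves Theorem 3. Section~\ref{sec:app} deduces Corollary 4.

\paragraph{Foundations.}
Spaces are compactly generated and weak Hausdorff. Manifolds are smooth and second countable, and have no boundary unless we say so. Topological categories are regarded as $\infty$-categories through the coherent nerve. Limits, colimits and Cartesian squares are meant in the homotopical sense. The $\infty$-category of $G$-spaces is that of presheaves on the orbit category, so fixed points preserve colimits.

\paragraph{Notation.}
Throughout, $G$ is a compact Lie group, subgroups are closed, and $\xi$ is a $G$-vector bundle over a $G$-CW complex $B$. All definitions apply to subgroups of $G$ by restriction. We write $\Ss$ for the $\infty$-category of spaces. A pointed space is \emph{$d$-connective} if $\pi_k$ is trivial for $k<d$. For a $K$-representation $V$, we write $V=V^K\oplus V_K$.

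\section{Factorization homology for compact Lie groups}\label{sec:FH}

In this section we define factorization homology and give a criterion for a functor to agree with it. Descent for cutting along parallel hypersurfaces takes the place of $\otimes$-excision.

\subsection{$\xi$-framed manifolds and disks}

\begin{mydef}
A \emph{$\xi$-framing} of a $G$-manifold $U$ is an equivariant bundle map $\theta\colon TU\to\xi$ which is an isomorphism on each fiber. A \emph{framed embedding} $(U,\theta)\to(U',\theta')$ is an equivariant open embedding $e$ together with a Moore path of framings from $\theta$ to $\theta'\circ de$. These form spaces $\Emb^\xi(U,U')$, where embeddings have the weak $C^\infty$ topology. Concatenation of paths gives a topological category $\mfld^{G,\xi}$.
\end{mydef}

Invariant open subsets inherit framings, and their inclusions are framed embeddings with paths of length zero. For $b\in B^H$, the representation $\xi_b$ is a $\xi$-framed $H$-manifold with the constant framing. By radial contraction, every $\xi$-framed $H$-representation is equivalent to one of these.

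\begin{mydef}
A \emph{$G$-disk} is a finite, possibly empty, disjoint union of $G$-manifolds $G\times_HW$, where $W$ is an $H$-representation. We call these its \emph{summands}, and the union of their zero sections its \emph{core}. Let $\disk^{G,\xi}\subset\mfld^{G,\xi}$ be the full subcategory of $G$-disks. The \emph{factorization homology} of a functor $F$ from $\disk^{G,\xi}$ to a cocomplete $\infty$-category is its left Kan extension
\[
\int_MF=\colim_{D\in\disk^{G,\xi}_{/M}}F(D).
\]
\end{mydef}

For finite $G$ and $B=*$, this is the colimit formula of \cite[\S3.3]{HKZ}.

\subsection{Cuts}

For a set $J$, let $\PP(J)$ be the poset of nonempty finite subsets of $J$, ordered by reverse inclusion. If $J$ is nonempty, this poset is cofiltered, hence weakly contractible.

\begin{mydef}
A \emph{cut} of a $G$-manifold $U$ is a smooth invariant function $f\colon U\to\R$ together with an infinite set $J$ of regular values. For $S\in\PP(J)$, put $U\cut S=U\setminus f^{-1}(S)$. A functor $F$ \emph{respects} the cut if
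\[
\colim_{S\in\PP(J)}F(U\cut S)\to F(U)
\]
is an equivalence. It \emph{respects sequential unions} if $\colim_iF(U_i)\simeq F(\bigcup_iU_i)$ for all increasing sequences of invariant open subsets.
\end{mydef}

We use the following form of the Seifert--van Kampen theorem.

\begin{thm}[{Lurie \cite[A.3.1]{HA}}]\label{thm:SvK}
Let $p\mapsto Y_p$ be an order-preserving map from a poset to the open subsets of a space $Y$. If $\{p\mid y\in Y_p\}$ is weakly contractible for every $y\in Y$, then $\colim_pY_p\simeq Y$.
\end{thm}

\begin{lem}\label{lem:shrink}
Let $D$ be a $\xi$-framed $G$-disk and let $U'\subset U$ be invariant and open. Then $\Emb^\xi(D,U')$ includes by a weak equivalence into the open subset of $\Emb^\xi(D,U)$ where the core is mapped into $U'$.
\end{lem}
\begin{proof}
First ignore framings. A compact family of embeddings which maps the core into $U'$ also maps a small disk bundle around it into $U'$. Precompose with a radial isotopy shrinking $D$ into that disk bundle. This deforms the family into the embeddings with image in $U'$, and preserves that subspace. The framed statement follows by taking homotopy fibers over the space of framings of $D$.
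\end{proof}

\begin{prop}\label{prop:FHcuts}
The left Kan extension to $\mfld^{G,\xi}$ of any functor defined on a full subcategory of $\disk^{G,\xi}$ respects cuts and sequential unions.
\end{prop}
\begin{proof}
The value of the Kan extension on $U$ is a colimit-preserving functor of the presheaf $\Emb^\xi(-,U)$ on that subcategory. It therefore suffices to treat $\Emb^\xi(D,-)$ for a disk $D$. Under any embedding, $f$ takes finitely many values on the core of $D$. Hence the $S$ for which the core lies in $U\cut S$ form the poset $\PP(J')$ of a cofinite subset $J'\subset J$. Lemma~\ref{lem:shrink} and Theorem~\ref{thm:SvK} give the claim for cuts. They also give it for sequential unions, because the core is compact.
\end{proof}

\subsection{Reduction to disks by Morse theory}

We use Wasserman's equivariant Morse theory \cite[\S4]{Wasserman}. Every $G$-manifold has a proper invariant smooth function $f$, bounded below, whose critical set consists of nondegenerate orbits. A critical orbit of value $c$ has a neighborhood which is a disk bundle in some $G\times_H(W_+\oplus W_-)$, and on which $f=c+|z_+|^2-|z_-|^2$.

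\begin{prop}\label{prop:generate}
Let $M$ be a $G$-manifold, whose components may have finitely many different dimensions. Let $\GG$ be a set of invariant open subsets of $M$ such that:
\begin{enumerate}
\item[(a)] every invariant open subset which is a $G$-disk lies in $\GG$;
\item[(b)] if $U$ has a cut with $U\cut S\in\GG$ for all $S$, then $U\in\GG$;
\item[(c)] $\GG$ is closed under increasing sequential unions.
\end{enumerate}
Then $M\in\GG$.
\end{prop}
\begin{proof}
\emph{Step 1: we may assume that $\GG$ is closed under finite disjoint unions.} Let $\GG'$ consist of those $U$ with the following property. If $O$ is an invariant open set disjoint from $U$, and $O\cup D\in\GG$ for every $G$-disk $D\subset U$, then $O\cup U\in\GG$.

Taking $O=\varnothing$ shows that $\GG'\subset\GG$. The set $\GG'$ clearly satisfies (a) and (c). For (b), remove one element from $J$ and extend $f$ over $O$ by that constant. Now let $U_1,U_2\in\GG'$ be disjoint, and let $O$ be as above for $U_1\cup U_2$. The property of $U_1$ gives $O\cup U_1\cup D\in\GG$ for every disk $D\subset U_2$. The property of $U_2$ then gives $O\cup U_1\cup U_2\in\GG$. Thus $U_1\cup U_2\in\GG'$, and we replace $\GG$ by $\GG'$.

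\emph{Step 2: the induction.} We show by induction on $\dim N$ that $\GG$ contains every invariant open subset of the form $N\times\R^k$, with trivial action on $\R^k$. The induction starts with $N=\varnothing$, and the case $k=0$ proves the proposition. Call an invariant open set $N'\subset N$ \emph{good} if $N'\times\R^k\in\GG$. Disks are good. By induction, so is every $N'$ of the form $N''\times\R$, which we call a cylinder.

Choose a Morse function $f$ on $N$ as above. By (c), it suffices to show that $f^{-1}(a,b)$ is good for regular values $a<b$. If $(a,b)$ contains no critical value, this set is a cylinder. In general, cut it along an interval $J\subset(a,b)$ of regular values. The pieces are $f^{-1}(a,\min S)$, $f^{-1}(\max S,b)$ and cylinders. By repeated use of (b), we may therefore assume that $(a,b)$ contains a single critical value $c$ and lies in $(c-\delta,c+\delta)$, where $\delta>0$ is as small as we wish.

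\emph{Step 3: one critical value.} Take $\delta$ so small that the finitely many critical orbits of value $c$ have disjoint Morse charts $\{|z|^2\le3\delta\}$. Choose a smooth invariant function $\rho$ which equals $|z|^2$ where $|z|^2\le2\delta$ and exceeds $2\delta$ elsewhere. Cut $f^{-1}(a,b)$ using $\rho$ and $J=(\delta,2\delta)$.

The piece where $\rho<\min S$ is a disjoint union of manifolds $G\times_H\Omega$, where
\[
\Omega=\{z\mid |z|^2<\min S,\ a<c+|z_+|^2-|z_-|^2<b\}.
\]
The set $\Omega$ is invariant, open and star-shaped about $0$. A radial reparametrization identifies it equivariantly with $W_+\oplus W_-$, so this piece is a disk.

Every other piece has as its closure in $f^{-1}(a,b)$ a manifold with boundary, on which $f$ is a proper submersion to $(a,b)$. The restriction of $f$ to the boundary is also a submersion. Indeed, the only possible critical values of $f$ on $\{|z|^2=s\}$ are $c\pm s$, and these lie outside $(a,b)$. The flow of an invariant lift of $d/dt$, tangent to the boundary, shows that these pieces are cylinders. Now (b) shows that $f^{-1}(a,b)$ is good.
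\end{proof}

\section{Nonabelian Poincar\'e duality for compact Lie groups}\label{sec:NPD}

In this section we prove the duality theorem, in a form which treats each fixed point space separately. For a point $x$ of a $K$-manifold $N$, with stabilizer $K_x$, put
\[
d_K(x;N)=\dim\bigl(T_xN/T_x(Kx)\bigr)^{K_x}.
\]
By the slice theorem, this is the dimension at $Kx$ of the orbit type stratum of $N/K$. It is at most $\dim(T_xN)^{K_x}$. If $N$ maps to $B$, we write $E_x$ for the fiber of $E$ over the image of $x$.

\begin{thm}\label{thm:NPD}
Let $M$ be a $\xi$-framed $G$-manifold, $E$ a coefficient system, and $K\subset G$ a subgroup. Suppose that $E_x^{K_x}$ is $d_K(x;M)$-connective for every $x\in M$. Then
\begin{equation}\label{eq:duality}
\int_M\Omega^\xi E\longrightarrow\Gamma_c(M;E)
\end{equation}
is an equivalence on $K$-fixed points. In particular, it is a $G$-equivalence if $E$ is $\xi$-connective.
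\end{thm}

\subsection{Compactly supported sections}\label{sec:sections}

We use a model for fibrations in which sections are strictly functorial.

\begin{mydef}
A \emph{coefficient system} is a $G$-map $E\to B$ with an equivariant \emph{zero section} and a \emph{transport}. A transport assigns to each Moore path from $b$ to $b'$ a pointed map $E_b\to E_{b'}$, continuously and equivariantly. It respects concatenation, and paths of length zero act as the identity.
\end{mydef}

A pointed $G$-space $X$ gives the coefficient system $B\times X$. More generally, let $E$ be any $G$-space over $B$ with a section, and let $\Pi B$ be the Moore path space. The double mapping cylinder $LE$ of
\[
B\longleftarrow\Pi B\longrightarrow E\times_B\Pi B,
\]
mapped to $B$ by endpoints of paths, is a coefficient system under concatenation. It is naturally weakly equivalent to $E$ over and under $B$. If $E$ already has a transport, this gives a weak equivalence $LE\to E$ of coefficient systems. We therefore take the $\infty$-category of coefficient systems to be $\Top^G_{B,*}$, the $\infty$-category of pointed objects in $G$-spaces over $B$, and apply $L$ without comment.

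For a locally compact $K$-space $N$ over $B$, let $\Gamma_c(N;E)$ be the $K$-space of lifts $N\to E$ which are zero outside a compact set. It is topologized as the union over these compact sets. Transport and extension by zero make $\Gamma_c(-;E)$ a topological functor from $\mfld^{G,\xi}$ to $G$-spaces. Its restriction to disks is $\Omega^\xi E$, and \eqref{eq:duality} is the canonical map out of the Kan extension. For $B=*$ and a pointed $G$-CW complex $X$, we have $\Gamma_c(M;X)=\Map_c(M,X)\simeq\Map_*(M^+,X)$. We abbreviate
\[
\Gamma^K(N)=\Gamma_c(N;E)^K.
\]

\begin{lem}\label{lem:fib}
Let $U$ be a $K$-manifold over $B$. Let $Z\subset U$ be a closed invariant subset which is a submanifold, or a codimension zero submanifold with boundary.
\begin{enumerate}
\item The restriction $\Gamma^K(U)\to\Gamma^K(Z)$ is a Serre fibration, and $\Gamma^K(U\setminus Z)$ includes into its fiber over zero by a weak equivalence.
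\item If $T$ is a closed tubular neighborhood of $Z$, then $\Gamma^K(T)\to\Gamma^K(Z)$ is a weak equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Y$ be one of $U\times[0,1]$, $U$ and $T$. Let $h_t$ be a proper equivariant homotopy of $Y$ which starts at the identity and is stationary on a closed invariant set $Y_0$. Choose an invariant function $\ell\colon Y\to[0,1]$ with zero set $Y_0$. For a section $a$ over $h_t(Y)$, define $(h_t^*a)(y)$ by transporting $a(h_ty)$ backwards along the track of $y$, parametrized with length $t\ell(y)$. Then $h_0^*a=a$, and $h_t^*a=a$ on $Y_0$. Moreover, $h_t^*a$ is zero at $y$ if $a$ is zero at $h_ty$, so compact supports are preserved.

A closed tubular neighborhood of $Z$, or of its boundary, gives a proper deformation retraction of $U\times[0,1]$ onto $U\times0\cup Z\times[0,1]$. The associated operator $h_1^*$ lifts homotopies. The neighborhood also gives a proper homotopy of $U$, stationary on $Z$, such that $h_1$ maps a neighborhood of $Z$ into $Z$. Then $h_t^*$ deforms the fiber into $\Gamma^K(U\setminus Z)$ and preserves the latter. This proves (1). For (2), the radial deformation retraction of $T$ gives a homotopy inverse $h_1^*$.
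\end{proof}

\begin{lem}\label{lem:conn}
Let $N$ be a $K$-manifold over $B$. If $\pi_k(E_x^{K_x})=0$ for all $x\in N$ and $k\le d_K(x;N)$, then $\Gamma^K(N)$ is connected.
\end{lem}
\begin{proof}
By Illman \cite{Illman}, $N$ has a locally finite $K$-CW structure. A cell $K/L\times D^m$ gives a continuous injection of the open $m$-disk into a stratum of $N/K$. Hence $m\le d_K(x;N)$ for $x$ in the interior of the cell. A given section is zero on a subcomplex containing all but finitely many cells. Deform it to zero relative to this subcomplex, one cell at a time. The obstruction on a cell $K/L\times D^m$ lies in $\pi_m(E_x^L)$, for an interior point $x$ with stabilizer $L$, and so vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:NPD}}

\begin{prop}\label{prop:Gammacuts}
Under the hypothesis of Theorem~\ref{thm:NPD}, the functor $\Gamma^K$ respects cuts and sequential unions of $G$-invariant open subsets of $M$.
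\end{prop}
\begin{proof}
A compact family of sections is supported in one compact set. This gives the statement on sequential unions.

Let $(f,J)$ be a cut of $U$, and put $C_s=f^{-1}(s)$ for $s\in J$. For $x\in C_s$ we have $T_xU\cong T_xC_s\oplus\R$, so $d_K(x;C_s)=d_K(x;M)-1$. By Lemma~\ref{lem:conn}, $\Gamma^K(C_s)$ is connected. By Lemma~\ref{lem:fib}, there are fiber sequences
\[
\Gamma^K(U\cut S)\longrightarrow\Gamma^K(U)\longrightarrow\prod_{s\in S}\Gamma^K(C_s),
\]
natural in $S\in\PP(J)$. Fix $a\in\Gamma^K(U)$, and let $N_s$ be the space of paths in $\Gamma^K(C_s)$ from $a|_{C_s}$ to zero. It is nonempty. Colimits of spaces commute with pullback, so the homotopy fiber of $\colim_S\Gamma^K(U\cut S)\to\Gamma^K(U)$ over $a$ is
\[
\colim_{S\in\PP(J)}\ \prod_{s\in S}N_s.
\]
This is the join of the spaces $N_s$ for $s\in J$, that is, the filtered colimit of their finite joins. A join of $k+1$ nonempty spaces is $(k-1)$-connected. Since $J$ is infinite, the homotopy fiber is contractible.
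\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NPD}]
Let $\GG$ be the set of $G$-invariant open subsets of $M$ for which \eqref{eq:duality} is an equivalence on $K$-fixed points. It contains the disks. It satisfies (b) and (c) of Proposition~\ref{prop:generate}, by Propositions~\ref{prop:FHcuts} and~\ref{prop:Gammacuts}. Hence $M\in\GG$.
\end{proof}

\begin{rem}
The theorem also applies with $K$ in place of $G$. The $K$-fixed points can therefore be computed with $K$-disks as well, which is how they are described by a parametrized colimit.
\end{rem}

\subsection{Necessity of the hypotheses}

\begin{thm}\label{thm:sharp}
A coefficient system $E$ is $\xi$-connective if and only if \eqref{eq:duality} is an $H$-equivalence for every subgroup $H\subset G$ and every $\xi$-framed $H$-manifold.
\end{thm}
\begin{proof}
One direction is Theorem~\ref{thm:NPD}. For the other, we use induction on subgroups, which is valid because $G$ has no infinite descending chain of closed subgroups. Assume that the connectivity condition holds for all proper subgroups of $H$. Let $b\in B^H$, and put $V=\xi_b$, $X=E_b$ and $d=\dim V^H$.

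Define a pointed $H$-space $X'\to X$, as a presheaf on the orbit category, by replacing $X^H$ by its $d$-connective cover and keeping the other fixed point spaces. Then $X'$ is $V$-connective. Put $Y=(\Omega^{V_H}X)^H$ and $Y'=(\Omega^{V_H}X')^H$. There is a map of fiber sequences
\[
\begin{tikzcd}
Y'\ar[r]\ar[d]&(X')^H\ar[r]\ar[d]&\Map(S(V_H),X')^H\ar[d,"\simeq"]\\
Y\ar[r]&X^H\ar[r]&\Map(S(V_H),X)^H.
\end{tikzcd}
\]
Applying $\Omega^d$ shows that $(\Omega^VX')^H\simeq(\Omega^VX)^H$. Every other summand of a $V$-framed $H$-disk has only proper stabilizers. Hence $\Map_c(D,X')^H\simeq\Map_c(D,X)^H$ for all $V$-framed $H$-disks $D$.

Duality holds for $X$ by assumption and for $X'$ by Theorem~\ref{thm:NPD}. Applying it to $(S^1)^d\times V_H$ gives $\Map((S^1)^d,Y')\simeq\Map((S^1)^d,Y)$. The map $Y'\to Y$ is a retract of this equivalence, so it is an equivalence. The common base of the two fiber sequences is connected by Lemma~\ref{lem:conn}. Therefore $(X')^H\simeq X^H$, and $X^H$ is $d$-connective.
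\end{proof}

Let $\int^{\mathrm{fin}}$ denote the left Kan extension from the disks whose core is a finite set.

\begin{thm}\label{thm:finite}
Let $E$ be $\xi$-connective, let $M$ be a $\xi$-framed $G$-manifold, and let $\nu$ be an invariant open tubular neighborhood of $M^{G_0}$. Then
\[
\Bigl(\int_M^{\mathrm{fin}}\Omega^\xi E\Bigr)^G\simeq\Gamma_c(\nu;E)^G.
\]
\end{thm}
\begin{proof}
Every finite orbit lies in $M^{G_0}$, so by Lemma~\ref{lem:shrink} we may replace $M$ by $\nu$. Let $\pi\colon\nu\to M^{G_0}$ be the projection. Let $\GG$ consist of the invariant open sets $N\subset M^{G_0}$ for which the natural map is an equivalence over $\pi^{-1}N$. If $N$ is a disk, then $\pi^{-1}N$ is a disk with finite core. Cuts and sequential unions pull back along $\pi$. Propositions~\ref{prop:FHcuts}, \ref{prop:Gammacuts} and~\ref{prop:generate} now give $M^{G_0}\in\GG$.
\end{proof}

\begin{ex}
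Let $G=S^1$ act on $M=S^1$ by rotation, and let $X$ be connected with trivial action. Then $\Map(M,X)^G=X$, whereas finite configurations give a point.
\end{ex}

\section{$\EE_\xi$-algebras and the recognition principle}\label{sec:rec}

In this section we define $\EE_\xi$-algebras and a delooping functor $\BB^\xi$, and prove the following theorem.

\begin{thm}\label{thm:rec}
The functors $\Omega^\xi$ and $\BB^\xi$ are inverse equivalences between $\xi$-connective coefficient systems and grouplike $\EE_\xi$-algebras. For an arbitrary $\EE_\xi$-algebra $A$, the unit $A\to\Omega^\xi\BB^\xi A$ is the initial map from $A$ to a grouplike algebra.
\end{thm}

\subsection{$\EE_\xi$-algebras}

For $K\subset H$, an $H$-disk need not be a $K$-disk. To express restriction to subgroups, we therefore record an algebra together with its factorization homology.

Call an $H$-manifold \emph{finitary} if it is the interior of a compact $H$-manifold with boundary. A \emph{partial embedding} from $U$ to $U'$ is a framed embedding into $U'$ of an invariant union of components of $U$, called its domain. Let $\M_H$ be the topological category of finitary $\xi$-framed $H$-manifolds and partial embeddings. We tacitly use a set of representatives for the objects.

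\begin{construction}
For $U\in\M_H$, put $\UU=G\times_HU$. The framing extends to a $G$-map from the vertical tangent bundle of $\UU\to G/H$ to $\xi$. For
\[
\varphi\in(G/H)^K=\Map_G(G/K,G/H),
\]
the fiber $U_\varphi$ of $\UU$ over $\varphi$ is thus an object of $\M_K$. The centralizer of $K$ has open orbits on the closed manifold $(G/H)^K$. Hence these fibers form a locally trivial bundle of $K$-manifolds.

Let $\M^\xi$ be the topological category whose objects are the pairs $(H,U)$ with $U\in\M_H$. A morphism $(H,U)\to(K,U')$ is a point $\varphi\in(G/H)^K$ together with a partial embedding $U_\varphi\to U'$. Equivalently, the second datum is a partial embedding $\varphi^*\UU\to\UU'$ of bundles over $G/K$, and these compose by pulling back. The morphism space is a fibration over $(G/H)^K$, so as functors on $\M_K$ we have
\begin{equation}\label{eq:corep}
\Map_{\M^\xi}\bigl((H,U),(K,-)\bigr)\simeq\colim_{\varphi\in(G/H)^K}\Map_{\M_K}(U_\varphi,-).
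\end{equation}
\end{construction}

For a functor $A\colon\M^\xi\to\Ss$, write $A_H=A(H,-)\colon\M_H\to\Ss$. For $K\subset H$, the projection $G/K\to G/H$ gives a restriction map $A_H(U)\to A_K(U)$.

We say that $A_H$ is \emph{generated by disks} if $\int_UA_H\to A_H(U)$ is an equivalence for every $U\in\M_H$. Equivalently, $A_H$ is left Kan extended from the full subcategory of disks in $\M_H$. Indeed, passing to the domain of a partial embedding is left adjoint to the inclusion of $\disk^{H,\xi}_{/U}$ into the corresponding slice for partial embeddings, so this inclusion is cofinal.

\begin{construction}\label{con:tube}
Let $U\in\M_K$. A \emph{tube} around $Z\subset U$ is a smooth invariant function $r\colon U\to[0,\infty)$ with zero set $Z$, such that $r^{-1}[0,1]$ is a closed tubular neighborhood of $Z$ on which $r$ is the squared norm. For $S\in\PP((0,1))$, put
\[
U\cut S=U\setminus r^{-1}(S),\qquad U_S=U\cut S\cap\{r<\max S\}.
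\]
These are finitary for the tubes used below. Discarding the components outside $U_S$ gives partial embeddings $U\cut S\to U_S$, and $U_{S'}\to U_S$ for $S\subset S'$. Define
\[
A_K(U|Z)=\colim_SA_K(U_S).
\]
If $A_K$ is generated by disks, Proposition~\ref{prop:FHcuts} gives a natural map
\[
q\colon A_K(U)\simeq\colim_SA_K(U\cut S)\longrightarrow A_K(U|Z).
\]
\end{construction}

Informally, $A_K(U|Z)$ is a one-sided bar construction: it is the space of configurations in the tube which may vanish at its outer boundary. We use two kinds of tubes.
\begin{itemize}
\item In a $K$-representation $V$, the squared norm of the projection to $V_K$ is a tube around $V^K$.
\item In $H\times_KW$, regarded as a $K$-manifold, a tube around the point $eK\in H/K$ pulls back to a tube around the slice $W$.
\end{itemize}

\begin{mydef}\label{def:alg}
An \emph{$\EE_\xi$-algebra} is a functor $A\colon\M^\xi\to\Ss$ which satisfies the following conditions for every subgroup $H$.
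\begin{enumerate}
\item[(A1)] $A_H(\varnothing)\simeq*$, and the projections induce equivalences $A_H(U\sqcup U')\simeq A_H(U)\times A_H(U')$.
\item[(A2)] $A_H$ is generated by disks.
\item[(A3)] (Wirthm\"uller condition) For every $\xi$-framed disk $U=H\times_KW$ and every tube around its slice as above, the composite
\[
A_H(U)\longrightarrow A_K(U)\xrightarrow{\ q\ }A_K(U|W)
\]
is an equivalence.
\end{enumerate}
Let $b\in B^H$ and $V=\xi_b$, and suppose that $V^H\ne0$. Placing two copies of $V$ side by side along a fixed vector makes $\pi_0A_H(V)$ a monoid. We call $A$ \emph{grouplike} if all these monoids are groups. When $B=*$ and $\xi=V$, we speak of \emph{$\EE_V$-algebras}.
\end{mydef}

\begin{rem}
If $H/K$ is finite, then $U_S=W$, and (A3) says that $A_H(H\times_KW)\simeq A_K(W)$. If $G$ is finite, disks are closed under restriction, so a functor satisfying (A2) is the same as a functor on the full subcategory of disks in $\M^\xi$. Conditions (A1) and (A3) are then the usual $G$-Segal conditions. For finite $G$ and $B=*$, Theorem~\ref{thm:rec} thus recovers the recognition principle of \cite{Juran}.
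\end{rem}

\subsection{Section spaces as $\EE_\xi$-algebras}

For a coefficient system $E$, restriction, transport and extension by zero make
\[
(H,U)\longmapsto\Gamma_c(U;E)^H=\Gamma_c(\UU;E)^G
\]
a topological functor on $\M^\xi$. We again denote it by $\Omega^\xi E$.

Let $\UU_0\subset\UU$ be a compact invariant submanifold whose complement is an open collar. The space above is equivalent to the space of equivariant sections over $\UU_0$ which are zero on $\partial\UU_0$. It is therefore corepresented in $\Top^G_{B,*}$ by
\[
P(\UU)=B\cup_{\partial\UU_0}\UU_0.
\]
Every functor on $\M^\xi$ is a colimit of corepresentable ones, so we obtain an adjunction
\[
\BB^\xi\colon\Fun(\M^\xi,\Ss)\rightleftarrows\Top^G_{B,*}\colon\Omega^\xi,
\]
in which $\BB^\xi$ takes the functor corepresented by $(H,U)$ to $P(\UU)$.

\begin{lem}\label{lem:tube}
Let $E$ be $\xi$-connective, and let $r$ be one of the tubes above, around $Z\subset U\in\M_K$. The squares
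\begin{equation}\label{eq:tube}
\begin{tikzcd}
\Gamma^K(U\cut S)\ar[r]\ar[d]&\Gamma^K(U)\ar[d]\\
\Gamma^K(U_S)\ar[r]&\Gamma^K(Z)
\end{tikzcd}
\end{equation}
are Cartesian, and their bottom maps induce an equivalence $(\Omega^\xi E)_K(U|Z)\simeq\Gamma^K(Z)$.
\end{lem}
\begin{proof}
Put $m=\max S$ and $T=\{r\le m\}$. By Lemma~\ref{lem:fib}(2), we may replace $Z$ by $T$ in the square. The right map is then a fibration. The strict pullback is the product of $\Gamma^K(U_S)$ with the space of sections which are zero on $T$. By Lemma~\ref{lem:fib}(1), it is equivalent to $\Gamma^K(U_S)\times\Gamma^K(U\setminus T)=\Gamma^K(U\cut S)$.

Now take the colimit over $S$. By Proposition~\ref{prop:Gammacuts}, the map $(\Omega^\xi E)_K(U|Z)\to\Gamma^K(Z)$ becomes an equivalence after pullback along $\Gamma^K(U)\to\Gamma^K(Z)$. It remains to see that the latter map is surjective on $\pi_0$. The space $\Gamma^K(\partial T)$ is connected by Lemma~\ref{lem:conn}. Hence any section over $T$ extends to $U$, by a nullhomotopy over an outer collar.
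\end{proof}

\begin{prop}\label{prop:isalg}
If $E$ is $\xi$-connective, then $\Omega^\xi E$ is a grouplike $\EE_\xi$-algebra. The functor $\Omega^\xi$ is conservative on $\xi$-connective coefficient systems.
\end{prop}
\begin{proof}
Condition (A1) is clear, and (A2) is Theorem~\ref{thm:NPD}. By Lemma~\ref{lem:tube}, the map in (A3) is equivalent to the restriction $\Gamma^H(H\times_KW)\to\Gamma^K(W)$, which is a homeomorphism. For $V=\xi_b$ we have $\Gamma^H(V)\simeq\Omega^{V^H}(\Omega^{V_H}E_b)^H$, so the algebra is grouplike.

Lemma~\ref{lem:tube} also gives $(\Omega^\xi E)_H(V|V^H)\simeq\Omega^d(E_b^H)$, naturally in $E$, where $d=\dim V^H$. Conservativity follows, since $\Omega^d$ detects equivalences between $d$-connective spaces.
\end{proof}

\subsection{Fixed points of the delooping}

Fix a subgroup $K$, and let $\zeta$ be the vector bundle $\xi^K\to B^K$. Its rank is locally constant. The constructions above, for the trivial group, give a category $\M^\zeta$ and an adjunction $\BB^\zeta\dashv\Omega^\zeta$. Taking fixed points defines a functor
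\[
\Phi\colon\M_K\to\M^\zeta,\qquad U\mapsto U^K,
\]
which takes disks to disks. We write $\Phi_!$ for left Kan extension along $\Phi$.

The only recognition theorem we use is the nonequivariant one, in the following form.

\begin{thm}[{May \cite{May}, Segal \cite{Segal}; see \cite[5.2.6.10]{HA} and \cite[\S4]{AF}}]\label{thm:May}
Let $Q\colon\M^\zeta\to\Ss$ be generated by disks. Then $\BB^\zeta Q$ is $\zeta$-connective. If $Q$ also satisfies (A1) on disks and is grouplike, then $Q\to\Omega^\zeta\BB^\zeta Q$ is an equivalence on disks.
\end{thm}

The first assertion is formal. A fiberwise connective cover induces an equivalence on sections over disks, so the identity of $\BB^\zeta Q$ lifts to its connective cover. In the second, the restriction of $Q$ to disks is a local system of grouplike $\EE_d$-algebras on $B^K$, where $d$ is the rank of $\zeta$. The assertion is then the classical recognition principle, applied fiberwise.

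For any $A\colon\M^\xi\to\Ss$, the unit and restriction to fixed points give a natural map
\begin{equation}\label{eq:scan}
A_K(U)\longrightarrow\Gamma_c(U;\BB^\xi A)^K\longrightarrow\Gamma_c\bigl(U^K;(\BB^\xi A)^K\bigr).
\end{equation}

\begin{lem}\label{lem:mate}
The adjoint $\BB^\zeta\Phi_!A_K\to(\BB^\xi A)^K$ of \eqref{eq:scan} is an equivalence.
\end{lem}
\begin{proof}
Both sides preserve colimits in $A$, so we may assume that $A$ is corepresented by $(H,U)$. Then $(\BB^\xi A)^K=B^K\cup_{\partial\UU_0^K}\UU_0^K$. Maps from this object to a coefficient system $E'$ over $B^K$ form the space $\Gamma_c(\UU^K;E')$. Under \eqref{eq:scan}, a section $t$ gives the transformation which sends the tautological morphism $(H,U)\to(K,U_\varphi)$ to the restriction of $t$ to $U_\varphi^K$. By \eqref{eq:corep} and the Yoneda lemma, we must therefore show that restriction
\[
\Gamma_c(\UU^K;E')\longrightarrow\lim_{\varphi\in(G/H)^K}\Gamma_c(U_\varphi^K;E')
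\]
is an equivalence. The target is the space of sections of the fibration over $(G/H)^K$ with fibers $\Gamma_c(U_\varphi^K;E')$. Since $\UU^K\to(G/H)^K$ is a fiber bundle over a compact manifold, the exponential law identifies it with the source.
\end{proof}

The next lemma computes $\Phi_!$ by tubes. Let $b_1,\dots,b_k\in B^K$, and put $V_i=\xi_{b_i}$ and $U=\coprod_iV_i$. For $\mathbf S=(S_1,\dots,S_k)\in\PP((0,1))^k$, use the tubes around the $V_i^K$ to define $U\cut{\mathbf S}=\coprod_iV_i\cut{S_i}$ and $U_{\mathbf S}=\coprod_i(V_i)_{S_i}$. The diagram $\mathbf S\mapsto\Phi(U_{\mathbf S})$ is constant with value $U^K$.

\begin{lem}\label{lem:Phi}
If $F\colon\M_K\to\Ss$ is generated by disks, then the natural map
\[
\colim_{\mathbf S}F(U_{\mathbf S})\longrightarrow(\Phi_!F)(U^K)
\]
is an equivalence.
\end{lem}
\begin{proof}
Both sides preserve colimits in $F$. We may therefore take $F=\Map_{\M_K}(D,-)$ for a $K$-disk $D$, in which case $\Phi_!F=\Map_{\M^\zeta}(D^K,-)$. Let $D_1\subset D$ be the union of the summands whose core is a point. Then $D^K=D_1^K$.

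\emph{Step 1: the fixed summands.} We claim that $\Map(D_1,U_{\mathbf S})\to\Map(D^K,U^K)$ is an equivalence for each $\mathbf S$. Both sides are disjoint unions indexed by the domain $D'\subset D_1$. Suppose that $D'$ has $j$ summands. Up to homotopy, an embedding of $D'$ is given by its values and derivatives at the centers, and the path of framings cancels the choice of derivatives. Evaluation at the centers thus identifies both $\Emb^\xi(D',U_{\mathbf S})$ and $\Emb^\zeta((D')^K,U^K)$ with the homotopy fiber of
\[
\operatorname{Conf}_j(U^K)\to(B^K)^j
\]
over the images of the centers of $D'$. This proves the claim.

\emph{Step 2: a filtration.} It remains to show that the subfunctor $\Map(D_1,-)\subset\Map(D,-)$ has the same colimit over $\mathbf S$. Adjoin the remaining domains $D'\not\subset D_1$ one at a time, in order of increasing number of summands. Composition can only shrink a domain, so each stage is a subfunctor. Let $F_0\subset F_1$ be the step which adjoins $D'$. Put $Y_{\mathbf S}=\Emb^\xi(D',U\cut{\mathbf S})$. Let $Y'_{\mathbf S}\subset Y_{\mathbf S}$ be the open and closed subspace of embeddings whose image is not contained in $U_{\mathbf S}$. Composition with $U\cut{\mathbf S}\to U_{\mathbf S}$ gives a square
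\[
\begin{tikzcd}
Y'_{\mathbf S}\ar[r]\ar[d]&Y_{\mathbf S}\ar[d]\\
F_0(U_{\mathbf S})\ar[r]&F_1(U_{\mathbf S}),
\end{tikzcd}
\]
natural in $\mathbf S$. It is a homotopy pushout, because both horizontal maps adjoin a disjoint copy of $\Emb^\xi(D',U_{\mathbf S})$. It therefore suffices to show that $Y_{\mathbf S}$ and $Y'_{\mathbf S}$ both have colimit $\Emb^\xi(D',U)$.

\emph{Step 3: the covers.} By Lemma~\ref{lem:shrink}, we may replace $Y_{\mathbf S}$ and $Y'_{\mathbf S}$ by the open subsets of $\Emb^\xi(D',U)$ defined by the same conditions on the core. We check the hypothesis of Theorem~\ref{thm:SvK}. Fix an embedding, and let $R_i$ be the finite set of values of $r$ on the part of its core in $V_i$. Put $m_i=\max(R_i\cup\{0\})$ and
\[
P_i=\PP\bigl((0,1)\setminus R_i\bigr),\qquad P_i'=\{S\in P_i\mid\max S<m_i\}.
\]
The embedding lies in $Y_{\mathbf S}$ exactly when $\mathbf S\in\prod_iP_i$, and this poset is weakly contractible. It lies in $Y'_{\mathbf S}$ exactly when $\mathbf S$ belongs to
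\[
\bigcup_{i:\,m_i>0}P_1\times\dots\times P_i'\times\dots\times P_k.
\]
Since $D'\not\subset D_1$, some orbit of the core lies outside $U^K$, so some $m_i$ is positive. For every such $i$, the poset $P_i'$ is $\PP$ of a nonempty set. Hence all terms of the union, and all their intersections, are weakly contractible. The terms are upward closed, so the nerve of the union is the union of their nerves. It follows that the union is weakly contractible.
\end{proof}

\begin{prop}\label{prop:fixed}
If $A$ is an $\EE_\xi$-algebra, then $E=\BB^\xi A$ is $\xi$-connective. If $A$ is grouplike, then for every $b\in B^K$ and $V=\xi_b$, the map \eqref{eq:scan} induces an equivalence
\[
A_K(V|V^K)\xrightarrow{\ \simeq\ }\Gamma_c(V^K;E)^K.
\]
\end{prop}
\begin{proof}
Put $Q=\Phi_!A_K$. It is generated by disks, because $A_K$ is and $\Phi$ takes disks to disks. By Lemma~\ref{lem:mate} and Theorem~\ref{thm:May}, $E^K\simeq\BB^\zeta Q$ is $\zeta$-connective. As $K$ was arbitrary, $E$ is $\xi$-connective.

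Every disk in $\M^\zeta$ is equivalent to one of the form $\coprod_iV_i^K$. Lemma~\ref{lem:Phi} and (A1) give
\[
Q\Bigl(\coprod_iV_i^K\Bigr)\simeq\prod_iA_K(V_i|V_i^K),
\]
compatibly with the projections. Thus $Q$ satisfies (A1) on disks, and $Q(V^K)\simeq A_K(V|V^K)$.

Every component of $Q(V^K)$ comes from some $A_K(V_S)$. The inclusion $V_S\subset V$ is the identity on fixed points, so $A_K(V_S)\to Q(V^K)$ factors through $A_K(V)$. Hence $\pi_0A_K(V)\to\pi_0Q(V^K)$ is surjective. When $V^K\neq0$, it is a map of monoids, by naturality for $V\sqcup V\to V$. So $Q$ is grouplike if $A$ is. In that case Theorem~\ref{thm:May} gives $Q(V^K)\simeq\Gamma_c(V^K;E^K)$, and by Lemma~\ref{lem:mate} this is the map induced by \eqref{eq:scan}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rec}}

\begin{proof}
Let $A$ be a grouplike algebra, and put $E=\BB^\xi A$ and $A'=\Omega^\xi E$. By Propositions~\ref{prop:fixed} and~\ref{prop:isalg}, $A'$ is an $\EE_\xi$-algebra. We show by induction on $K$ that the unit $\eta\colon A_K\to A'_K$ is an equivalence. Assume this for all proper subgroups of $K$.

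\emph{Manifolds without fixed points.} For $L\subsetneq K$, condition (A3) expresses the value on $K\times_LW$ naturally in terms of $A_L$, and likewise for $A'$. So $\eta$ is an equivalence on $K\times_LW$. By (A1), it is an equivalence on all $K$-disks without fixed points. By (A2), it is an equivalence on every $U\in\M_K$ with $U^K=\varnothing$.

\emph{Representations.} Let $b\in B^K$ and $V=\xi_b$, and use the tube around $V^K$. Consider the diagram
\[
\begin{tikzcd}
A_K(V\cut S)\ar[r,"\eta"]\ar[d]&A'_K(V\cut S)\ar[r]\ar[d]&A'_K(V)\ar[d]\\
A_K(V_S)\ar[r,"\eta"]&A'_K(V_S)\ar[r]&\Gamma_c(V^K;E)^K,
\end{tikzcd}
\]
which is natural in $S$. We have $V\cut S=V_S\sqcup\{r>\max S\}$, and the second summand has no fixed points. The left square is therefore Cartesian, by (A1) and the previous paragraph. The right square is \eqref{eq:tube}. Taking the colimit of the outer rectangles over $S$ gives a Cartesian square
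\[
\begin{tikzcd}
A_K(V)\ar[r,"\eta"]\ar[d,"q"']&A'_K(V)\ar[d]\\
A_K(V|V^K)\ar[r]&\Gamma_c(V^K;E)^K.
\end{tikzcd}
\]
The bottom map is an equivalence by Proposition~\ref{prop:fixed}, so the top map is one too. By (A1), $\eta$ is now an equivalence on all $K$-disks, and by (A2) on all of $\M_K$. This completes the induction.

\emph{The counit.} Let $E$ be any $\xi$-connective coefficient system. Then $\Omega^\xi E$ is a grouplike algebra, so its unit is an equivalence. By the triangle identity, $\Omega^\xi$ takes the counit $\BB^\xi\Omega^\xi E\to E$ to an equivalence. Its source and target are $\xi$-connective, so the counit is an equivalence by Proposition~\ref{prop:isalg}. This proves the first assertion of the theorem.

\emph{Group completion.} For an arbitrary algebra $A$, the coefficient system $\BB^\xi A$ is $\xi$-connective, so $\Omega^\xi\BB^\xi A$ is a grouplike algebra. Every grouplike algebra has the form $\Omega^\xi E$ with $E$ $\xi$-connective, and
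\[
\Map(\Omega^\xi\BB^\xi A,\Omega^\xi E)\simeq\Map(\BB^\xi A,E)\simeq\Map(A,\Omega^\xi E).\qedhere
\]
\end{proof}

\section{Applications}\label{sec:app}

In this section we deduce the three parts of Corollary 4.

\subsection{Factorization homology of grouplike algebras}

Let $A$ be an $\EE_\xi$-algebra. For a $\xi$-framed $G$-disk $D$, the presheaf $G/K\mapsto A_K(D)$ is a $G$-space. This defines a functor from $\disk^{G,\xi}$ to $G$-spaces, and we write $\int_MA$ for its factorization homology. For $A=\Omega^\xi E$, this is the functor of Section~\ref{sec:sections}.

\begin{cor}
For every grouplike $\EE_\xi$-algebra $A$ and every $\xi$-framed $G$-manifold $M$, there is a natural equivalence of $G$-spaces
\[
\int_MA\simeq\Gamma_c(M;\BB^\xi A).
\]
\end{cor}
\begin{proof}
By Theorem~\ref{thm:rec}, $A\simeq\Omega^\xi\BB^\xi A$ and $\BB^\xi A$ is $\xi$-connective. Apply Theorem~\ref{thm:NPD}.
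\end{proof}

\subsection{$V$-fold and infinite loop spaces}

Now let $B=*$. The \emph{underlying $G$-space} of an $\EE_V$-algebra is its value on $V$, pointed by the inclusion $\varnothing\subset V$. Write $\Alg_V^{\mathrm{gp}}$ for the $\infty$-category of grouplike $\EE_V$-algebras.

\begin{cor}
A pointed $G$-space is equivalent to $\Omega^VX$ for some pointed $G$-space $X$ if and only if it underlies a grouplike $\EE_V$-algebra.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:rec}, it suffices to show that $X$ can be taken to be $V$-connective. Let $X'\to X$ be the cellularization with respect to the objects $G/H_+\wedge S^V$. Then $\Omega^VX'\simeq\Omega^VX$. The space $(G/H_+\wedge S^V)^K=(G/H)^K_+\wedge S^{V^K}$ is $(\dim V^K)$-connective, and this property is preserved by pointed colimits. Hence $X'$ is $V$-connective.
\end{proof}

\begin{cor}
Restriction along $U\mapsto U\times W$ defines a functor $\Alg^{\mathrm{gp}}_{V\oplus W}\to\Alg^{\mathrm{gp}}_V$. If $V_1\subset V_2\subset\cdots$ exhausts a complete $G$-universe, then $\lim_i\Alg^{\mathrm{gp}}_{V_i}$ is equivalent to the $\infty$-category of connective genuine $G$-spectra.
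\end{cor}
\begin{proof}
Let $X$ be $(V\oplus W)$-connective. Restriction takes $\Omega^{V\oplus W}X$ to $\Omega^V(\Omega^WX)$. We claim that $\Omega^WX$ is $V$-connective. Let $k<\dim V^H$. At a point $x\in W\times\R^k$ with stabilizer $L\subset H$, we have
\[
d_H(x;W\times\R^k)\le\dim W^L+k<\dim(V\oplus W)^L.
\]
By Lemma~\ref{lem:conn}, $\pi_k((\Omega^WX)^H)=\pi_0\Map_c(W\times\R^k,X)^H$ is trivial, as claimed.

Theorem~\ref{thm:rec} now gives the first assertion. It also identifies the limit with the $\infty$-category of $\Omega$-$G$-spectra indexed on the $V_i$ whose $i$th space is $V_i$-connective for every $i$. These are the connective $G$-spectra. Indeed, suppose that $T$ is connective. Then $S^{V_H}\wedge T$ is a connective $H$-spectrum, so $\pi_k^H(S^V\wedge T)=0$ for $k<\dim V^H$. Conversely, suppose that each space $T_i$ is $V_i$-connective. Given $k>0$, choose $i$ with $V_i\cong\R^k\oplus W$. Then $\pi_{-k}^HT=\pi_0((\Omega^WT_i)^H)$, which is trivial by the claim.
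\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} D.~Ayala and J.~Francis, \emph{Factorization homology of topological manifolds}, J. Topol. 8 (2015), 1045--1084.

\bibitem{AFT} D.~Ayala, J.~Francis and H.~L.~Tanaka, \emph{Factorization homology of stratified spaces}, Selecta Math. 23 (2017), 293--362.

\bibitem{Blumberg} A.~J.~Blumberg, \emph{Continuous functors as a model for the equivariant stable homotopy category}, Algebr. Geom. Topol. 6 (2006), 2257--2295.

\bibitem{BHM} A.~J.~Blumberg, M.~A.~Hill and M.~A.~Mandell, \emph{Norms for compact Lie groups in equivariant stable homotopy theory}, arXiv:2212.11404.

\bibitem{CW} J.~Caruso and S.~Waner, \emph{An approximation theorem for equivariant loop spaces in the compact Lie case}, Pacific J. Math. 117 (1985), 27--49.

\bibitem{GM} B.~J.~Guillou and J.~P.~May, \emph{Equivariant iterated loop space theory and permutative $G$-categories}, Algebr. Geom. Topol. 17 (2017), 3259--3339.

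\bibitem{Horev} A.~Horev, \emph{Genuine equivariant factorization homology}, arXiv:1910.07226.

\bibitem{HKZ} A.~Horev, I.~Klang and F.~Zou, \emph{Equivariant nonabelian Poincar\'e duality and equivariant factorization homology of Thom spectra}, with an appendix by J.~Hahn and D.~Wilson, arXiv:2006.13348.

\bibitem{Illman} S.~Illman, \emph{The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983), 487--501.

\bibitem{Juran} B.~Juran, \emph{A genuine equivariant recognition principle for finite groups}, arXiv:2508.04421.

\bibitem{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{May} J.~P.~May, \emph{The Geometry of Iterated Loop Spaces}, Lecture Notes in Math. 271, Springer, 1972.

\bibitem{McDuff} D.~McDuff, \emph{Configuration spaces of positive and negative particles}, Topology 14 (1975), 91--107.

\bibitem{Miladinovic} A.~Miladinovi\'c, \emph{Applications of equivariant factorization homology}, arXiv:2508.12911.

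\bibitem{Salvatore} P.~Salvatore, \emph{Configuration spaces with summable labels}, in Cohomological Methods in Homotopy Theory, Progr. Math. 196, Birkh\"auser, 2001, 375--395.

\bibitem{Segal} G.~Segal, \emph{Configuration-spaces and iterated loop-spaces}, Invent. Math. 21 (1973), 213--221.

\bibitem{Wasserman} A.~G.~Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969), 127--150.

\bibitem{Zou} F.~Zou, \emph{A geometric approach to equivariant factorization homology and nonabelian Poincar\'e duality}, arXiv:2008.08234.

\end{thebibliography}

\end{document}
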